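\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\Cm{\mathbb{C}}\def\Dm{\mathbb{D}}\def\Rm{\mathbb{R}}\def\Sm{\mathbb{S}}\def\Zm{\mathbb{Z}}
\def\A{\mathcal{A}}\def\G{\mathcal{G}}\def\HH{\mathcal{H}}\def\K{\mathcal{K}}
\def\OO{\mathcal{O}}\def\PP{\mathcal{P}}\def\Gt{\widetilde{\mathcal{G}}}
\def\Db{\overline{\mathbb{D}}}\def\dbar{\overline{\partial}}

\title{Boundary distance functions of simple surfaces:\\ a range characterization in fan-beam coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which functions of two points on a circle are boundary distance functions of simple Riemannian surfaces. To a candidate $d$ satisfying the obvious local conditions, we attach an explicit bounded operator on a Hardy space, related to the boundary operators used to invert X-ray transforms. We prove that $d$ comes from a simple metric if and only if this operator has closed range. In that case, we reconstruct the surface and its metric from the kernel and the cokernel of the operator.
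\end{abstract}

\section{Introduction}

Let $(M,g)$ be a {\em simple} surface, that is, a smooth, compact, connected, non-trapping Riemannian surface with strictly convex boundary and no conjugate points. Such a surface is a disc, and any two of its points are joined by a unique geodesic \cite[Ch.~3]{PSU23}. Its {\em boundary distance function} $d_g$ is the restriction of the distance to $\partial M\times\partial M$. Tensor tomography originates in the linearization of the map $g\mapsto d_g$. Pestov and Uhlmann \cite{PU05} proved that this map is injective up to isometry, which settled Michel's conjecture \cite{Mi} in dimension two.

The question studied here concerns the range of this map: given a function $d$, how can one tell whether $d=d_g$ for some simple metric $g$, and how is $g$ then constructed?

For X-ray transforms, the range is described by a boundary operator $P$, built from the scattering relation and the fiberwise Hilbert transform \cite{PU04}. There are extensions to attenuated transforms \cite{AMU} and to the non-Abelian transform \cite{BP}, in which the metric is again given. For Finsler metrics, the nonlinear question has a flexible answer: essentially, only local inequalities on $d$ are needed \cite{Ar,BI}. Riemannian distance functions should in addition obey a nonlinear version of the Helgason--Ludwig moment conditions. We are not aware of any earlier characterization of them.

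Our starting point is Monard's treatment \cite{Mo} of attenuated tensor tomography on the Euclidean disc. There, the nonzero singular values of $P$ stay away from zero. This yields a bounded pseudo-inverse, out of which the fiberwise holomorphic transport solutions needed for reconstruction are built. A holomorphic version of $P$ can be written down from $d$ alone, whether or not there is a surface behind it. We show that its spectral gap at zero is precisely the condition for a Riemannian surface to exist. No closeness to a reference metric is assumed.

Several ideas come from elsewhere. LeBrun and Mason \cite{LM02,LM10}, in their work on Zoll surfaces, recover points as holomorphic discs attached to the space of geodesics, and the metric from a two-form. Complex geometry of this kind was brought to transport equations on simple surfaces by Bohr, Monard and Paternain \cite{BP,BMP}. The criterion is modelled on the theorem of Boutet de Monvel, Burns and Kohn that a compact, strictly pseudoconvex CR three-manifold is embeddable if and only if $\dbar_b$ has closed range, see \cite{Ko,BE}. Dirichlet-to-Neumann maps of surfaces have been characterized through traces of holomorphic functions in \cite{HM,BK}.

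Three features separate the present problem from that of \cite{LM02,LM10}:
\begin{itemize}
\item No ambient complex surface is given. Complex coordinates near each disc are produced by solving linear equations at the boundary.
\item The discs must be holomorphic for infinitely many functions at once. This overdetermined condition is propagated inward by a Hartogs-type argument.
\item No additional hypothesis is available to rule out degenerate discs. The continuity of the pseudo-inverse serves this purpose.
\end{itemize}

\section{Main results}

\paragraph{Spaces and notation.} After scaling, the boundary is $\Gamma=\Rm/2\pi\Zm$, parameterized by arclength. We call a symmetric function $d:\Gamma^2\to\Rm$ {\em admissible} if it is smooth with $\partial_s\partial_t d>0$ off the diagonal, and if near the diagonal
\begin{align}
d(s,t)=|t-s|\left(1-(t-s)^2\mu(s,t)\right),\qquad \mu \text{ smooth and positive}. \label{eq:adm}
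\end{align}
For a simple surface, $d_g$ is admissible: the first condition says that boundary points are not conjugate, and $24\mu(s,s)$ is the squared geodesic curvature of the boundary.

Given an admissible $d$, define the {\em fan-beam angle} $\alpha\in[0,\pi]$ and the variable $w$ by
\[
\cos\alpha(s,t)=-\partial_s d(s,t),\qquad w(s,t)=e^{2i\alpha(s,t)},\qquad 0\le t-s\le 2\pi.
\]
If $d=d_g$, then $\alpha$ is the angle between the boundary and the geodesic from $s$ to $t$. In all cases, $w$ is smooth on $\Gamma^2$ and $w(s,\cdot):\Gamma\to\Sm^1$ is an orientation-preserving diffeomorphism (see \S\ref{sec:chords}). Let $\HH\subset L^2(\Gamma^2,ds\,dt)$ be the space of {\em fiberwise holomorphic} functions, those $u$ such that for almost every $s$, $u(s,\cdot)$ has no negative Fourier modes in the variable $w$. Let $L^2_-$ be the space of antisymmetric functions. Our boundary operator is
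\begin{align}
\PP:\HH\to L^2_-,\qquad \PP u(s,t):=u(s,t)-u(t,s). \label{eq:P}
\end{align}
It depends on $d$ through its domain.

\paragraph{Characterization of boundary distance functions.}

\begin{theorem}\label{thm:main}
For an admissible function $d$, the following are equivalent.
\begin{itemize}
\item[(i)] $d$ is the boundary distance function of a simple surface.
\item[(ii)] $\PP$ has closed range.
\item[(iii)] $\PP$ has only finitely many singular values in the interval $(0,1)$.
\end{itemize}
\end{theorem}

\begin{remark}
In the notation of \cite{PU04,Mo}, $\PP$ is the restriction of $A_-^*$ to even, fiberwise holomorphic functions. It is related to $P$ by $A_-^*(Id+iH)A_+=iP$. For the Euclidean disc, $w=e^{i(t-s)}$ and $\HH$ is spanned by the $e^{i(js+kt)}$ with $k\ge0$. The nonzero singular values of $\PP$ are then $\sqrt2$ and $2$.
\end{remark}

The criterion fails for most admissible functions, even if all their derivatives at the diagonal are prescribed.

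\begin{theorem}\label{thm:generic}
Fix an admissible $d_0$. Among the admissible $d$ for which $d-d_0$ is smooth and flat on the diagonal, those satisfying (i) form a meagre set in the $C^\infty$ topology.
\end{theorem}

\paragraph{Reconstruction.} The space of {\em chords} is the M\"obius band $\G=\Gamma^2/\{(s,t)\sim(t,s)\}$, with coordinates $(s+t,(t-s)^2)$ near its boundary. Smooth functions on $\G$ are smooth symmetric functions on $\Gamma^2$. Its double cover is the cylinder of oriented chords
\[
\Gt=\{0\le t-s\le2\pi\}/(2\pi,2\pi)\Zm,\qquad\text{with area form}\quad \omega:=\partial_s\partial_t d\ ds\wedge dt .
\]
The deck transformation $R(s,t)=(t,s+2\pi)$ satisfies $R^*\omega=-\omega$. The smooth kernel and cokernel of $\PP$ are
\[
\A:=\HH\cap C^\infty(\G),\qquad
\K:=\Big\{G=f\,ds\wedge dt:\ f\in L^2_-\cap C^\infty,\ \int_{\Gamma^2}uG=0\ \ \forall u\in\HH\Big\}.
\]
Elements of $\K$ are smooth two-forms on $\G$. Let $\OO$ be the algebra of functions holomorphic in the unit disc $\Dm$ and smooth on $\Db$, identified with their traces on $\Sm^1$, and let $\OO^*$ consist of those without zeros in $\Db$. We write $z=e^{2i\theta}$ on $\Sm^1$.

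For $b\in\Gamma$, define $c^b:\Sm^1\to\G$ by $c^b(w(b,t))=\{b,t\}$. A {\em loop} is a smooth map $c:\Sm^1\to\G$ homotopic to $c^b$. We also write $c(\theta)$ for a lift to $\Gt$, so that $c(\theta+\pi)=Rc(\theta)$. A loop is {\em holomorphic} if $h\circ c\in\OO$ for all $h\in\A$. It is a {\em pencil} if, in addition,
\begin{align}
(G/\omega)\circ c\in e^{3i\theta}\OO\qquad\text{for all }G\in\K. \label{eq:pencil}
\end{align}
Pencils which differ by a translation of $\theta$ are identified.

\begin{theorem}\label{thm:recons}
Let $(M,g)$ be simple and $d=d_g$. For $x\in M$, let $c^x(\theta)$ be the pair of endpoints of the geodesic through $x$ with angle $\theta$. Then the holomorphic loops are exactly the M\"obius reparameterizations of the $c^x$. The map $x\mapsto c^x$ is a bijection from $M$ onto the set of pencils, and
\begin{align}
|e|_g^2=\frac1\pi\int_0^{2\pi}\omega(\partial_\theta c^x,\partial_e c^x)^2\,d\theta,\qquad e\in T_xM. \label{eq:metric}
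\end{align}
\end{theorem}

In particular, this recovers the uniqueness theorem of \cite{PU05} without passing through the Dirichlet-to-Neumann map.

\medskip
{\bf Outline and additional results.} Section \ref{sec:prelim} treats the space of chords and the spectrum of $\PP$, and shows that (ii) and (iii) are equivalent. Section \ref{sec:nec} proves that (i) implies (ii). The converse occupies Section \ref{sec:suff}. There we construct elements of $\A$ with prescribed zeros (\S\ref{sec:zeros}), deform pencils (\S\ref{sec:local}), put a metric on the set of pencils (\S\ref{sec:surface}), and show that it is simple (\S\ref{sec:compact}--\ref{sec:end}). Theorem \ref{thm:generic} is proved in Section \ref{sec:generic}. The Hartogs-type statement, Proposition \ref{prop:hartogs}, is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geometry of the space of chords}\label{sec:chords}

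As $t$ runs from $s$ to $s+2\pi$, $-\partial_sd$ decreases from $1$ to $-1$, and $\sin\alpha\,\partial_t\alpha=\partial_s\partial_td$. Extend $\alpha$ to $\Rm^2$ by $\alpha(s,t+2\pi)=\alpha(s,t)+\pi$. On both sides of the diagonal, \eqref{eq:adm} gives
\[
\sin(\alpha/2)=(t-s)\sqrt{(3\mu-(t-s)\partial_s\mu)/2}.
\]
Hence $\alpha$ is smooth and $\partial_t\alpha>0$ everywhere. Also by \eqref{eq:adm}, $\omega$ is smooth and nonvanishing up to $\partial\Gt$, for the smooth structure lifted from $\G$.

Let $G=f\,ds\wedge dt$ with $f$ smooth and antisymmetric, and write $G=\hat f\,ds\wedge dw$. Then $G\in\K$ if and only if $\hat f\in\HH$. In particular, $dh\wedge dh'\in\K$ for $h,h'\in\A$. Since $\omega=\sin\alpha\,ds\wedge d\alpha$, we have
\begin{align}
G/\omega=-4e^{3i\alpha}\,\hat f/(w-1), \label{eq:ratio}
\end{align}
and $\hat f$ vanishes at $w=1$. Thus each $c^b$ is a pencil.

We will often use that, for $G\in\K$ and $k\in L^2(\Gamma^2)$,
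\begin{align}
\int_{\Gamma^2}kG=0\quad\text{if $k\in\HH$, if $k$ is symmetric, or if $k$ depends on one variable only.} \label{eq:orth}
\end{align}
The last case follows from the first two, since functions of $s$ belong to $\HH$.

\subsection{The boundary operator and its pseudo-inverse}

Let $\Pi$ be the orthogonal projection onto $\HH$. Let $\Pi'$ be its conjugate by the exchange of $s$ and $t$, and set $T:=(\Pi+\Pi')|_{L^2_-}$. On $L^2_-$ we have $\PP^*=2\Pi$ and $\PP\Pi=T$, so that $\PP\PP^*=2T$.

\begin{lemma}\label{lem:smoothing}
The projection $\Pi$ is continuous on $C^\infty(\Gamma^2)$, and $T(T-1)(T-2)$ is continuous from $L^2_-$ to $C^\infty(\Gamma^2)$.
\end{lemma}

\begin{proof}
Let $\Pi_s^+,\Pi_t^+$ be the projections onto nonnegative Fourier modes in $s$ and in $t$. For fixed $s$, let $C$ be the Cauchy projection in the variable $w$, acting on $L^2(dt)$. The kernel of $C-\Pi^+_t$ is
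\[
\frac1{2\pi i}\,\partial_{t'}\log\frac{w(s,t')-w(s,t)}{e^{it'}-e^{it}},
\]
which is smooth in $(s,t,t')$. The orthogonal projection with the same range as $C$ is given by the Kerzman--Stein formula \cite{KS}
\begin{align}
C\,(Id+C-C^*)^{-1}. \label{eq:KS}
\end{align}
Therefore $\Pi=\Pi_t^++K$, where $K$ acts in $t$ with a smooth kernel $K(s;t,t')$. Likewise $\Pi'=\Pi_s^++K'$.

The kernel of $[K,\Pi^+_s]$ is $K(s;t,t')-K(s';t,t')$ times the Cauchy kernel in $(s,s')$. The kernel of $KK'$ is $K(s;t,t')K(t';s,s')$. Both are smooth, so $[\Pi,\Pi']$ has a smooth kernel. The polynomial $T(T-1)(T-2)$ vanishes for commuting projections, hence it is a sum of products containing this commutator.
\end{proof}

It follows that the spectrum of $\PP\PP^*$ outside $\{0,2,4\}$ consists of isolated eigenvalues of finite multiplicity. Thus (ii) and (iii) both say that the spectrum of $T$ does not accumulate at $0$.

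\begin{lemma}\label{lem:dagger}
Suppose that $\PP$ has closed range. There is a continuous linear map $\PP^\dagger:L^2_-\cap C^\infty\to\HH\cap C^\infty$ such that $\PP\PP^\dagger f=f$ whenever $\int fG=0$ for all $G\in\K$.
\end{lemma}

\begin{proof}
On the spectrum of $T$, let $\chi(\lambda)=1/\lambda$ for $\lambda\ne0$, and $\chi(0)=0$. Then $\chi$ is the sum of a quadratic polynomial and of $\lambda(\lambda-1)(\lambda-2)$ times a bounded function. By Lemma \ref{lem:smoothing}, $\chi(T)$ is continuous on smooth functions. Set $\PP^\dagger:=\Pi\chi(T)$. The function $f':=f-\PP\PP^\dagger f$ is the projection of $f$ onto $\ker T=\ker\PP^*$, and it is smooth. Hence $G=\overline{f'}\,ds\wedge dt$ lies in $\K$, and $\|f'\|^2=\int fG=0$.
\end{proof}

\section{Closed range on simple surfaces. Necessity in Theorem \ref{thm:main}}\label{sec:nec}

Let $(M,g)$ be simple, oriented compatibly with $\Gamma$, with geodesic vector field $X$ on the unit circle bundle $SM$. We use three known facts, all of which can also be found in \cite{PSU23}.
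\begin{itemize}
\item[(F1)] A smooth function on $\partial SM$ which is invariant under the scattering relation is the trace of a unique smooth solution of $Xh=0$ \cite{PU05}.
\item[(F2)] If $f$ is a smooth function (resp.\ one-form) on $M$, then $Xv=-f$ has a smooth, fiberwise holomorphic solution which is odd (resp.\ even) \cite{SU,PSU12}.
\item[(F3)] The X-ray transform of a smooth function satisfies $\|f\|_{L^2(M)}\le C\|If\|_{H^1(\partial_+SM)}$ \cite{Mu}.
\end{itemize}
By the open mapping theorem, the extension in (F1) is continuous in $C^\infty$, and a sequence of functions tending to $0$ in $C^\infty(M)$ admits solutions in (F2) tending to $0$ in $C^\infty(SM)$.

Through $(s,w)$, functions on $\Gamma^2$ are even functions on $\partial SM$. The symmetric ones are those invariant under the scattering relation. If $\theta$ is the angle with a global unit vector field, then $X\theta$ is a one-form. So (F2) gives an even, fiberwise holomorphic $\phi$ such that $q:=e^{i\theta+\phi}$ satisfies $Xq=0$.

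Suppose that $T$ has a sequence of positive eigenvalues $\varepsilon\to0$, with unit eigenfunctions $f$. By Lemma \ref{lem:smoothing}, $\|f\|_{H^m}\le C_m\varepsilon^{-1}$ for every $m$. Since $\|\Pi f\|^2=\varepsilon/2$, the unit vectors $u:=\Pi f/\|\Pi f\|$ satisfy
\begin{align}
u\perp\ker\PP,\qquad \|\PP u\|=\sqrt{2\varepsilon},\qquad \|u\|_{H^m}\le C_m\varepsilon^{-3/2}. \label{eq:quasi}
\end{align}
By interpolation, $\|\PP u\|_{H^1}=O(\varepsilon^{1/4})$.

Extend the symmetric function $h:=u-\frac12\PP u$ by (F1), and split the odd function $qh=v_-+v_+$ into its negative and positive modes. As $X$ shifts modes by one,
\begin{align}
Xv_-=-Xv_+=:f_0 \label{eq:split}
\end{align}
is a function on $M$. On $\partial SM$, $qu$ has only positive modes, so $v_-=O(\varepsilon^{1/4})$ in $H^1(\partial SM)$. By (F3), $\|f_0\|_{L^2}=O(\varepsilon^{1/4})$. Moreover $\|f_0\|_{H^m}=O(\varepsilon^{-3/2})$ for every $m$, so that $f_0\to0$ in $C^\infty(M)$ by interpolation.

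Choose odd, fiberwise holomorphic solutions of $Xv=-f_0$ with $v\to0$. Then $h':=(v_+-v)/q$ is even, invariant and fiberwise holomorphic, so its trace lies in $\ker\PP$. On the boundary,
\[
u-h'=\tfrac12\PP u+(v_-+v)/q\to0\quad\text{in }L^2 .
\]
This contradicts $\|u\|=1$ and $u\perp\ker\PP$. Hence (i) implies (ii). \qed

\section{Reconstruction. Proofs of Theorems \ref{thm:main} and \ref{thm:recons}}\label{sec:suff}

Throughout this section, $d$ is admissible and $\PP$ has closed range. Loops carry the $C^\infty$ topology.

\subsection{Invariant functions with prescribed zeros}\label{sec:zeros}

Call a loop $c=(s(\theta),t(\theta))$ {\em monotone} if it avoids $\partial\G$ and $s'>0$. Let $\vartheta$ be the inverse function of $\theta\mapsto s(\theta)$. Since $t(\theta)=s(\theta+\pi)$, the lift of $c$ is a graph $t=\iota(s)$, where $\vartheta(\iota(s))=\vartheta(s)+\pi$. We treat monotone loops and the loops $c^b$ together, setting
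\begin{align*}
\rho_c&:=-\cos\tfrac{\vartheta(t)-\vartheta(s)}2,& \sigma&:=1 &&\text{if $c$ is monotone},\\
\rho_c&:=\sin\tfrac{b-s}2\,\sin\tfrac{t-b}2,& \sigma&:=\sin\tfrac{b-s}2,\quad \iota:=b &&\text{if }c=c^b.
\end{align*}
In both cases, $\rho_c$ is a real function on $\Gt$ which vanishes exactly on the lift of $c$, with nonzero differential there, and $\rho_ce^{i(s+t)/2}\in C^\infty(\G)$. Define
\begin{align}
o_c(G):=\int_{\Gt}\Big(\pi\,1_{\{t>\iota(s)\}}-\frac{t-s}2\Big)G,\qquad G\in\K, \label{eq:o}
\end{align}
where $s$ ranges over $(b-2\pi,b)$ if $c=c^b$. In that case the bracket equals $(s-\hat t)/2$, with $\hat t$ the representative of $t$ in $(b-2\pi,b)$. So $o_{c^b}=0$ by \eqref{eq:orth}.

\begin{lemma}\label{lem:F}
If $o_c=0$, there is $\phi_c\in C^\infty(\G)$ such that $F_c:=\rho_c\,e^{i(s+t)/2+\phi_c}$ belongs to $\A$. Among monotone loops, $\phi_c$ depends continuously on $c$.
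\end{lemma}

\begin{proof}
Write $\alpha_\iota(s):=\alpha(s,\iota(s))$ and $w_\iota:=e^{2i\alpha_\iota}$, and let
\[
k:=\log\frac{2\sigma\sin(\alpha-\alpha_\iota)}{\rho_c}+i\Big(\alpha-\frac{t-s}2\Big).
\]
The quotient is smooth and positive on $\Gamma^2$, so $k\in C^\infty(\Gamma^2)$. The function
\[
\log(1-w/w_\iota)=\log|2\sin(\alpha-\alpha_\iota)|+i\big(\alpha-\alpha_\iota+\tfrac\pi2-\pi1_{\{t>\iota(s)\}}\big)
\]
belongs to $\HH$. The difference between $k$ and this function is the sum of $-\log|\rho_c|$, which is symmetric, of a function of $s$, and of $i$ times the bracket in \eqref{eq:o}. Therefore $\int kG=i\,o_c(G)=0$ for all $G\in\K$.

Set $v:=\PP^\dagger(k(s,t)-k(t,s))$. By Lemma \ref{lem:dagger}, $\phi_c:=k-v$ is symmetric. Finally,
\begin{align}
F_c=-i\sigma e^{i(s-\alpha_\iota)}\,(w-w_\iota)\,e^{-v}, \label{eq:F}
\end{align}
and the right-hand side lies in $\HH$.
\end{proof}

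Along $c$, define $\nu_c$ by $dF_c=\nu_c\,\omega(\partial_\theta c,\cdot)$. By the form of $F_c$, the function $e^{-i\theta}\nu_c$ has no zeros on $\Sm^1$ and has winding number zero.

A {\em chart} for a pencil $c$ is a pair $\Psi=(p,\zeta)$ of elements of $\A$ such that $p\circ c$ extends to an embedding of $\Db$, and $(dp\wedge d\zeta/\omega)\circ c\in e^{3i\theta}\OO^*$.

\begin{lemma}\label{lem:p}
Let $c=c^b$, or let $c$ be a monotone pencil with $o_c=0$ and $e^{-i\theta}\nu_c\in\OO$. Then there is $p_c\in\A$ with $p_c\circ c=z$, and $(p_c,F_c)$ is a chart for $c$.
\end{lemma}

\begin{proof}
Define a smooth $u\in\HH$ by
\[
u:=e^{2i\vartheta(s)}\quad(c\text{ monotone}),\qquad u:=\frac{w(s,t)\,w(b,s)}{w(s,b)}\quad(c=c^b).
\]
Then $u=z$ at the points of $\Gamma^2$ above $c(z)$. Hence $f:=\PP u/F_c$ is smooth and antisymmetric. If $\int fG=0$ for all $G\in\K$, then $p_c:=u-F_c\PP^\dagger f$ lies in $\A$ and $p_c\circ c=z$. In that case $dp_c\wedge dF_c/\omega=2iz\nu_c$ along $c$, which lies in $e^{3i\theta}\OO^*$ by \eqref{eq:pencil} and the argument principle.

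To compute $\int fG$, write $G=\hat f\,ds\wedge dw$. We use the half-residue formula
\begin{align}
\text{p.v.}\oint\frac{a(w)\,dw}{w-w_0}=\pi i\,a(w_0),\qquad a\in\OO,\quad |w_0|=1. \label{eq:half}
\end{align}

Let $c$ be monotone. By symmetry, \eqref{eq:F} and \eqref{eq:half},
\[
\int fG=2\lim_{\varepsilon\to0}\int_{|\rho_c|>\varepsilon}\frac{uG}{F_c}
=2\pi i\int_{t=\iota(s)}\frac{u\hat f}{\partial_wF_c}\,ds
=2\pi i\int_0^{2\pi}z\,\frac{(G/\omega)\circ c}{\nu_c}\,d\theta .
\]
Since $e^{-i\theta}\nu_c\in\OO^*$, the last integrand lies in $z^2\OO$, and the integral vanishes.

Let $c=c^b$. Then $F_c$ is a constant multiple of $(e^{is}-e^{ib})(e^{it}-e^{ib})e^{\phi_c}$. By dominated convergence and symmetry, $\int fG$ is a constant multiple of
\[
\lim_{r\downarrow1}\int\frac{u\,e^{-\phi_c}\,G}{(e^{is}-re^{ib})(e^{it}-re^{ib})}.
\]
This is the pairing of a smooth function with a tensor product of distributions, so we may pair in $t$ first. For each $s$, this gives a principal value minus $\pi i$ times a residue, and both are invariant under the change of variable $t\mapsto w$. By \eqref{eq:F}, $(e^{it}-e^{ib})e^{\phi_c}$ equals $w-w_\iota$ times an element of $\OO^*$. So the two terms cancel by \eqref{eq:half}.
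\end{proof}

The zero sets of the functions $F_{c^b}$ show that $\A$ separates the points of $\G$. Every chord lies on some $c^b$, so at every chord some form $dp\wedge d\zeta$, with $p,\zeta\in\A$, is nonzero.

\begin{lemma}\label{lem:cross}
Let $c$ be as in Lemma \ref{lem:p} and let $c'$ be a holomorphic loop. Then either $c'$ is a M\"obius reparameterization of $c$, or it meets $c$ exactly once, transversally. Consequently, every holomorphic loop is either monotone or a M\"obius reparameterization of some $c^b$.
\end{lemma}

\begin{proof}
We have $F_c\circ c'=(\rho_c\circ c')\,e^{i\theta}e^{\chi}$ with $\chi\in C^\infty(\Sm^1)$. Write $\chi=\chi_0+\chi_1$ with $\chi_0$ real and $\chi_1\in\OO$. The function $(\rho_c\circ c')e^{\chi_0}$ is real and lies in $e^{-i\theta}\OO$, so it is a linear combination of $\cos\theta$ and $\sin\theta$. If it is nonzero, it has one simple zero modulo $\pi$. Otherwise $c'=c\circ(p_c\circ c')$, where $p_c\circ c'\in\OO$ is unimodular of degree one on $\Sm^1$, hence a M\"obius map.

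Now suppose that $c'$ is transversal to every $c^b$. A loop through $\{b,b\}$ is tangent there to $\partial\G$, hence to $c^b$, so $c'$ avoids $\partial\G$. Transversality then says that $s'\neq0$, and $s(\theta+2\pi)=s(\theta)+2\pi$ gives $s'>0$.
\end{proof}

\subsection{Local families of holomorphic discs}\label{sec:local}

We use the following standard regularity statement.
\begin{itemize}
\item[(F4)] A continuous holomorphic map from a half-disc to $\Cm^2$, which sends the diameter into a smooth totally real surface, is smooth up to the diameter \cite{Ch}. If such maps converge uniformly to another one, they converge locally in $C^\infty$.
\end{itemize}
The second assertion follows from \cite[Theorem 4.1.1]{MS}. The gradient bound required there holds because rescaling at a point of blow-up would produce a nonconstant limit, contradicting equicontinuity.

Let $c_0$ be a pencil with a chart $\Psi=(p,\zeta)$, and let $\Omega:=dp\wedge d\zeta$. Enlarge $\G$ to an open band, and extend $\Psi$ and $\omega$ smoothly. Since $\Omega\ne0$ along $c_0$, the map $\Psi$ embeds a tubular neighborhood $N$ of $c_0$ as a totally real surface of $\Cm^2$, which we identify with $N$. The next statement is an instance of the deformation theory in \cite{Fo,LM02}.

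\begin{proposition}\label{prop:family}
There are a neighborhood $U$ of $0\in\Rm^2$ and a smooth map $\psi:U\times\Db\to\Cm^2$ such that the $\psi_x$ are embedded holomorphic discs with boundary loops $c_x\subset N$, and $\psi_0=\Psi\circ c_0$. Every such disc close to $\psi_0$ is a M\"obius reparameterization of exactly one $\psi_x$. Moreover:
\begin{itemize}
\item[(a)] At $x=0$, the map $e\mapsto n_e:=\omega(\partial_\theta c_x,\partial_ec_x)$ is an isomorphism from $\Rm^2$ onto the span of $\cos\theta$ and $\sin\theta$. For all $x\in U$ and $e\ne0$, $\partial_ec_x$ is tangent to $c_x$ at exactly one point.
\item[(b)] For $x\ne x'$, the discs $\psi_x(\Db)$ and $\psi_{x'}(\Db)$ meet in exactly one point. It lies on both boundaries, and $c_x,c_{x'}$ are transversal there.
\item[(c)] The real Jacobian of $\psi$ is $1-|z|^2$ times a nonvanishing smooth function.
\end{itemize}
\end{proposition}

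\begin{proof}
Consider the smooth map which sends $c\in H^2(\Sm^1,N)$ to the negative Fourier part of $\Psi\circ c$. Let $J$ be a vector field along $c_0$, let $n:=\omega(\partial_\theta c_0,J)$, and write
\[
d\Psi(J)=A\,\psi_0'+B\,\big(0,1/(p\circ c_0)'\big)
\]
in this holomorphic frame. By the definition of a chart,
\[
B=\det(\psi_0',d\Psi(J))=\frac{\Omega(\partial_\theta c_0,J)}{2iz}=k\,e^{i\theta}n,\qquad k\in\OO^* .
\]
Here $n$ is an arbitrary real function with $n(\theta+\pi)=-n(\theta)$. So $B$ is arbitrary modulo holomorphic functions, and it is holomorphic exactly when $n$ is a combination of $\cos\theta$ and $\sin\theta$. Adding $\tau\partial_\theta c_0$ to $J$, with $\tau$ real, adds $2iz\tau$ to $A$. This term is also arbitrary modulo holomorphic functions, and it is holomorphic exactly for the three-dimensional space of M\"obius fields.

The linearization is thus onto, with five-dimensional kernel. We remove the M\"obius freedom by requiring that three points of $\Sm^1$ be mapped to fixed arcs transversal to $c_0$. The implicit function theorem then gives the family and (a), the last claim of (a) holding by $C^1$ continuity. The family is smooth by (F4) and the same argument in each $H^m$.

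At $x=0$, we have $\det(\psi_0',\partial_e\psi)=k(z)(a_e+\overline{a_e}z)$, where $e\mapsto a_e\in\Cm$ is an isomorphism. The Jacobian there is therefore a nonzero multiple of $|k|^2(1-|z|^2)$. For every $x$ it vanishes on $|z|=1$, because $\psi$ maps $U\times\Sm^1$ into a surface. This gives (c) for small $U$.

For (b), let $e=(x'-x)/|x'-x|$. Extend $\psi$ smoothly to a slightly larger disc, and solve the first component of $\psi_{x'}(z')=\psi_x(z)$ for $z'$. The second component, divided by $|x'-x|\,k/(p\circ c_0)'$, becomes an equation which is $C^1$-close to $a_e+\overline{a_e}z=0$. It has at most one solution in $\Db$. On the other hand, $c_{x'}$ is a normal graph over $c_x$. Its height, measured with $\omega$ and divided by $|x'-x|$, is $C^1$-close to $n_e$, so it has a simple zero.
\end{proof}

For $\gamma\in N$, define the {\em line} $\ell_\gamma:=\{x\in U:\gamma\in c_x\}$. We say that coordinates $(x_1,x_2)$ on $U'\subset U$ are {\em straight} if they map $U'$ onto an open rectangle and each level set of $x_2$ has the form $\ell_\gamma\cap U'$.

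To construct some, take coordinates $(m,y)$ on $N$, centered at a point of $c_0$ where $c_0$ is tangent to $\{y=0\}$. Near this point, $c_x$ is a graph $y=Y(x,m)$. By (a),
\begin{align}
x_1:=\partial_mY(x,0),\qquad x_2:=Y(x,0) \label{eq:coords}
\end{align}
are coordinates centered at $x=0$, in which $\ell_{(m,y)}=\{x_2+mx_1+O(m^2)=y\}$. For all small $(m,y)$, the coordinates $(x_1,\pm(Y(\cdot,m)-y))$ are straight on a set containing a fixed neighborhood of $0$.

\begin{proposition}\label{prop:hartogs}
If $U$ is small enough, the following holds. Let $h\in C^\infty(N)$ and $E_h:=\{x\in U:h\circ c_x\in\OO\}$. In straight coordinates on $U'$, let $C\subset U'\cap\{x_2\ge0\}$ be a compact domain with piecewise smooth boundary. If $\partial C\subset E_h\cup\{x_2=0\}$, then $C\subset E_h$.
\end{proposition}

\subsection{The surface of pencils}\label{sec:surface}

The function $(\Omega/\omega)^2$ winds three times along $c_0$, so it has a smooth cube root $Q$ on $N$. Let $E$ be the set of $x\in U$ such that $c_x$ lies in $\G$ and is a M\"obius reparameterization of a pencil. We claim that, if $c_x\subset\G$,
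\begin{align}
x\in E\quad\Longleftrightarrow\quad x\in E_h\ \text{ for all }h\in\A\cup\{G/\Omega:G\in\K\}\cup\{Q\}. \label{eq:E}
\end{align}
Indeed, along such a pencil $\Omega/\omega\in e^{3i\theta}\OO^*$ by the argument principle, so $Q\in z\OO^*$ and $G/\Omega\in\OO$. Conversely, if $Q\circ c_x\in\OO$, it has a single zero, and moving this zero to the origin gives \eqref{eq:pencil}. This also shows that the parameterization as a pencil is unique, and depends smoothly on $x$. The set $E$ is closed in $U$, and it parameterizes a neighborhood of $c_0$ in the space of pencils.

Call a pencil $c_0$ {\em regular} if it has a chart for which $E$ contains every $x$ near $0$ with $c_x\subset\G$. Since a chart for $c_0$ is also a chart for nearby pencils, this is an open condition.

\begin{lemma}\label{lem:bdry}
Each $c^b$ is regular. Near it, $E=\{x_2\ge x_1^2/16\}$ in suitable straight coordinates, and the bounding parabola consists of the pencils $c^{b'}$.
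\end{lemma}

\begin{proof}
Use \eqref{eq:coords} with $m=\frac{s+t}2-b$ and $y=(t-s)^2$. The loop $c^{b+\delta}$ is the graph $y=4(m-\delta)^2$, so it has coordinates $(-8\delta,4\delta^2)$. The function $\min_mY(x,m)$ is smooth, has differential $dx_2$ at $0$, and vanishes on this parabola. So near $0$, $c_x\subset\G$ if and only if $x_2\ge x_1^2/16$. Extend the functions in \eqref{eq:E} smoothly to $N$, and apply Proposition \ref{prop:hartogs} to $C=\{x_1^2/16\le x_2\le y_0\}$, with $y_0$ small, in the coordinates $(x_1,y_0-x_2)$.
\end{proof}

By Lemma \ref{lem:cross}, all other pencils avoid $\partial\G$. The regular pencils thus form a smooth surface with boundary $\{c^b\}\cong\Gamma$. Let $M_d$ be the connected component containing this boundary. By Proposition \ref{prop:family}(a), applied at each point, formula \eqref{eq:metric} defines a smooth Riemannian metric on $M_d$.

Let $S$ be the circle bundle of pairs $(c,\gamma)$, where $c\in M_d$ and $\gamma\in\Gt$ lies on the lift of $c$. We call $\mathrm{ev}(c,\gamma):=\gamma$ the {\em label}. In local coordinates $(x,\theta)$ on $S$, set
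\[
\lambda:=-\partial_\theta n_{e_1}\,dx_1-\partial_\theta n_{e_2}\,dx_2 .
\]
As $\theta$ varies, this covector runs once through the unit circle. This identifies $S$ with the unit cotangent bundle of $M_d$, and $\lambda$ with the Liouville form.

\begin{lemma}\label{lem:geod}
The label is constant along the geodesic flow. The boundary of $M_d$ is strictly convex and has $b$ as arclength. The covectors with label $(s,t)$ at $c^s$ and at $c^t$ have tangential components $-\partial_sd$ and $\partial_td$, respectively.
\end{lemma}

\begin{proof}
Since $\partial_\theta^2n_e=-n_e$, the closed form $d\lambda-\mathrm{ev}^*\omega$ is annihilated by $\partial_\theta$. It is therefore the pullback of a form on $M_d$. The map $\theta\mapsto\theta+\pi$ changes the sign of both $\lambda$ and $\mathrm{ev}^*\omega$, so this form is zero. Thus $d\lambda=\mathrm{ev}^*\omega$, and the geodesic vector field spans $\ker d\lambda=\ker d(\mathrm{ev})$.

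In particular, the horizontal segments in Lemma \ref{lem:bdry} are geodesics, which gives strict convexity. Along the boundary, $\omega=\sin\alpha\,ds\wedge d\alpha$ gives $n_{\partial_s}=-\sin\alpha$. So $|\partial_s|=1$ and $\lambda(\partial_s)=\cos\alpha=-\partial_sd$. The value at $c^t$ follows by applying $R$.
\end{proof}

\subsection{Compactness}\label{sec:compact}

\begin{lemma}\label{lem:interior}
Every interior point $c$ of $M_d$ satisfies the hypotheses of Lemma \ref{lem:p}.
\end{lemma}

\begin{proof}
The pencil $c$ is monotone by Lemma \ref{lem:cross}. The derivative of \eqref{eq:o} in a direction $e\in T_cM_d$ is
\[
\pm\pi\int_0^{2\pi}G(\partial_\theta c,\partial_ec)\,d\theta=\pm\pi\int_0^{2\pi}\big((G/\omega)\circ c\big)\,n_e\,d\theta .
\]
This vanishes, because the first factor has modes $\ge3$ and the second has modes $\pm1$. As $c\to c^b$, we have $\iota(s)\to b$ for every $s\in(b-2\pi,b)$, so $o_c(G)\to o_{c^b}(G)=0$. By connectedness, $o_c=0$.

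Next, $F_c\circ c'\in\OO$ for all $c'\in M_d$. Differentiating at $c'=c$ gives $\nu_cn_e\in\OO$ for all $e$, hence $e^{-i\theta}\nu_c\in\OO$.
\end{proof}

\begin{proposition}\label{prop:compact}
Every sequence in $M_d$ has a subsequence converging to a pencil which admits a chart.
\end{proposition}

\begin{proof}
We may assume that the pencils $c_j=(s_j,t_j)$ are monotone. By Helly's theorem, after extraction $s_j$ and $t_j$ converge pointwise to nondecreasing functions $s$ and $t$. Let $c=(s,t)$.

For $h\in\A$, the function $h\circ c$ has bounded variation and no negative Fourier modes. By the theorem of F.\ and M.\ Riesz, it has no jumps. As $\A$ separates points, the two one-sided limits of $c$ at any $\theta$ agree in $\G$. A jump of $s+t$ is therefore a multiple of $2\pi$. Since $s+t$ increases by $2\pi$ over one period, such a jump would make $c$ equal to a single chord $\gamma$ almost everywhere. But $(G/\omega)^2\circ c_j$ has mean zero by \eqref{eq:pencil}, so every $G\in\K$ would vanish at $\gamma$, and we saw after Lemma \ref{lem:p} that this is false.

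Hence $s$ and $t$ are continuous, and the convergence is uniform. Near each chord, some pair of elements of $\A$ is a totally real embedding. By the maximum principle and (F4), $c_j\to c$ in $C^\infty$, so $c$ is a pencil.

If $c=c^b$, it has a chart. Otherwise it is monotone by Lemma \ref{lem:cross}, and $o_c=\lim o_{c_j}=0$. By the continuity in Lemma \ref{lem:F}, $e^{-i\theta}\nu_c=\lim e^{-i\theta}\nu_{c_j}$ lies in $\OO$. Lemma \ref{lem:p} now provides a chart.
\end{proof}

\subsection{End of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that $M_d$ is simple, with boundary distance function $d$.

{\em Step 1: lengths.} For $\gamma=(s,t)$ in the interior of $\Gt$, the geodesic through $c^s$ with label $\gamma$ is transversal to the boundary. Follow it inward. Let $\mathcal B$ be the set of $\gamma$ for which it reaches the boundary again. Exactly two boundary covectors have label $\gamma$, so it must then end at $c^t$, transversally. Hence $\mathcal B$ is open, and the signed travel time $\tau$ is smooth on it. By the first variation formula and Lemma \ref{lem:geod}, $\tau-d$ is locally constant.

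The horizontal segments of Lemma \ref{lem:bdry} give a curve in $\mathcal B$ along which $\tau$ and $d$ tend to $0$. So $\tau=d$ on the component $\mathcal B_0$ of $\mathcal B$ containing this curve.

{\em Step 2: every chord is realized.} Let $\gamma_j\in\mathcal B_0$ converge to an interior point $\gamma$ of $\Gt$, and suppose that $\gamma\notin\mathcal B$. The lengths $d(\gamma_j)$ are bounded, so the geodesic with label $\gamma$ exists only for a finite time. It therefore leaves every compact subset of $M_d$. By Proposition \ref{prop:compact}, it accumulates at a pencil $c_0\notin M_d$ which has a chart. This pencil contains $\gamma$ and avoids $\partial\G$.

Take its local family, with $U$ so small that all the $c_x$ avoid $\partial\G$, and use the coordinates \eqref{eq:coords} centered at $\gamma$. Our geodesic passes through a point $(-a,0)\in M_d$, with $a\neq0$ as small as we wish. Since $M_d$ is a surface, $E$ contains a neighborhood of this point. For large $j$, the geodesic with label $\gamma_j$ passes close to this point. Its two ends lie outside $U$, so it follows $\ell_{\gamma_j}$ all the way across a fixed coordinate rectangle. Since $E$ is closed, it contains the axis $\{x_2=0\}$ of this rectangle.

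For small $m\ne0$, consider the line $\ell_{(m,y)}$ through $(a,0)$. Together with the axis and $\{x_1=-a\}$, it bounds a thin triangle whose other two sides lie in $E$. By \eqref{eq:E} and Proposition \ref{prop:hartogs}, the triangle lies in $E$. The two triangles obtained for the two signs of $m$ cover a neighborhood of $0$. So $c_0$ is regular. As it lies in the closure of $M_d$, it belongs to $M_d$, a contradiction. Thus $\mathcal B_0$ is open and closed, and it is the whole interior of $\Gt$.

{\em Step 3: simplicity.} Let $S'\subset S$ be the union of these geodesics and of the covectors tangent to the boundary. It is compact, because $\tau=d$ is continuous and vanishes on $\partial\Gt$. It is open, by transversality and strict convexity. Since $S$ is connected, $S'=S$. So $M_d$ is compact and non-trapping.

A geodesic does not pass twice through a point, since the point and the label determine the covector. If two points $c,c'$ were conjugate along the geodesic with label $\gamma$, the linearized flow would match their vertical directions. The curves $c$ and $c'$ would then be tangent at $\gamma$, which Lemmas \ref{lem:cross} and \ref{lem:interior} exclude. Hence $M_d$ is simple. Its geodesics minimize length, so its boundary distance function is $\tau=d$.
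\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recons}]
By Section \ref{sec:nec}, the construction of $M_d$ applies. Suppose that a holomorphic loop $c'$ is not a reparameterization of any element of $M_d$. By Lemma \ref{lem:cross}, it meets each $c\in M_d$ at a single chord, which is not in $\partial\G$ and depends continuously on $c$. This defines a continuous line field on the disc $M_d$ which is nowhere tangent to the boundary, contradicting the Poincar\'e--Hopf theorem. So all holomorphic loops come from $M_d$, and $M_d$ is the set of all pencils.

Let $h\in\A$, extended to $SM$ by (F1). In \eqref{eq:split}, $v_-$ now vanishes on $\partial SM$. By (F3), $f_0=0$ and then $v_-=0$. So $h=v_+/q$ is fiberwise holomorphic on all of $SM$. By \eqref{eq:ratio}, $q^{-3}G/\omega\in\A$ for every $G\in\K$. It follows that each $c^x$ is a pencil.

The map $x\mapsto c^x$ from $M$ to $M_d$ is smooth by (F1) and injective. It sends boundary to boundary and interior to interior. The pullback of $\omega$ to $SM$ is the differential of the Liouville form, so $\omega(\partial_\theta c^x,\partial_ec^x)$ is, up to sign, the component of $e$ normal to the direction $\theta$. This gives \eqref{eq:metric}. The map is thus a local isometry with open and closed image, so it is onto.
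\end{proof}

\section{Non-Riemannian data. Proof of Theorem \ref{thm:generic}}\label{sec:generic}

The functions considered form an open subset of an affine Fr\'echet space. Let $\mathcal N(d)$ be the number of singular values of $\PP$ in $(0,1)$, with multiplicity. By \eqref{eq:KS}, $\Pi$ is norm-continuous in $d$, so each set $\{\mathcal N\le n\}$ is closed. By Theorem \ref{thm:main}, it suffices to show that these sets have empty interior. If one does not, then $\mathcal N$ has a finite local maximum at some $d$.

Let $d_\varepsilon=d+\varepsilon\delta$, with $\delta$ real, smooth, symmetric and zero near the diagonal. The singular values counted by $\mathcal N(d)$ persist, and no others appear in $(0,1)$. So the nonzero singular values for $d_\varepsilon$ are bounded below, uniformly for small $\varepsilon$.

Write $h\in\A$ as a function of $(s,w)$, and substitute $w_\varepsilon$ for $w$. This gives $h_\varepsilon\in\HH_\varepsilon$ with
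\[
h_\varepsilon=h+\varepsilon\dot h+O(\varepsilon^2),\qquad \dot h=\frac{\partial_th\ \partial_s\delta}{\partial_s\partial_td}.
\]
By the lower bound, there are bounded $v_\varepsilon\in\HH_\varepsilon$ with $\PP v_\varepsilon=\varepsilon^{-1}\PP h_\varepsilon$. A weak limit $v$ lies in $\HH$, and $\dot h-v$ is symmetric. By \eqref{eq:orth}, symmetrization under $R$ and an integration by parts, we get for all $G\in\K$
\[
0=\int_{\Gamma^2}\dot h\,G=\frac12\int_{\Gt}(G/\omega)\,d\delta\wedge dh=-\frac12\int_{\Gt}\delta\ d(G/\omega)\wedge dh .
\]
The density of $d(G/\omega)\wedge dh$ is symmetric and $\delta$ is arbitrary, so this form vanishes. By Lemma \ref{lem:p}, the $dh$ span every complexified cotangent space. Hence $G/\omega$ is constant, and it is zero because it is odd under $R$. This contradicts $\K\ne0$. \qed

\appendix

\section{Proof of Proposition \ref{prop:hartogs}}

The argument uses the holomorphic dependence of moment integrals on a moving complex curve, an idea familiar from the complex Plateau problem \cite{DH}.

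{\em Step 1: a $\dbar$-closed form.} Let $\tilde h(x,\cdot)$ be the harmonic extension of $h\circ c_x$. It is smooth on $U\times\Db$. By Proposition \ref{prop:family}, $\psi$ is a diffeomorphism from $U\times\Dm$ onto an open subset of $\Cm^2$, and we also view $\tilde h$ as a function on this set.

Its gradient in $\Cm^2$ is bounded over $C$. Indeed, at each point of $U\times\Sm^1$, some nonzero vector tangent to $U\times\Sm^1$ is annihilated by $d\psi$, hence also by $d\tilde h$. So the numerators in Cramer's rule for the gradient vanish on $|z|=1$, and (c) gives the bound.

Let $\beta:=\dbar\tilde h$ on $\psi(C\times\Dm)$, and $\beta:=0$ elsewhere. For a test form $\eta$ of type $(2,0)$, Stokes' formula gives
\[
\int_{\Cm^2}\beta\wedge\dbar\eta=\pm\int_{\partial(C\times\Db)}d\tilde h\wedge\psi^*\eta .
\]
On $C\times\Sm^1$, the integrand is pulled back from the surface $N$, so it vanishes. On $(\partial C\cap E_h)\times\Dm$, both factors annihilate $\partial_{\bar z}$, so it vanishes as well. Therefore
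\[
\operatorname{supp}\beta\subset\psi(C\times\Db),\qquad \operatorname{supp}\dbar\beta\subset\psi\big((C\cap\{x_2=0\})\times\Db\big).
\]

{\em Step 2: displaced discs.} Let $x,x'\in U'$ with $x_2'<x_2$. At the point $\gamma$ where $c_x$ and $c_{x'}$ meet, set $\xi=\partial_\theta\psi_x$, $\xi'=\partial_\theta\psi_{x'}$ and $J=\partial_{x_1}\psi_x$. These vectors lie in $T_\gamma N$, so
\[
\kappa(x,x'):=\det(\xi,J)/\det(\xi,\xi')
\]
is real. By (a), $\partial_{x_1}c_x$ is tangent to $c_x$ only at the point $\gamma_0$ for which $\ell_{\gamma_0}$ is the horizontal through $x$. Since $x'\notin\ell_{\gamma_0}$, we have $\gamma\ne\gamma_0$ and $\kappa\ne0$. The set of such pairs $(x,x')$ is connected, so after changing the sign of $x_1$ if necessary, $\kappa<0$.

With $\partial_\theta=2iz\partial_z$ and a large constant $\Lambda$, define the holomorphic discs
\[
L_{x,\varepsilon}:=\psi_x+i\varepsilon\,(\partial_{x_1}-\Lambda\partial_\theta)\psi_x,\qquad\varepsilon>0 .
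\]
We claim the following, for small $\varepsilon$ and uniformly for $(x,x')$ in a given compact set:
\begin{itemize}
\item[(1)] $L_{x,\varepsilon}(\Db)$ misses $\psi_{x'}(\Db)$, if $x_2'<x_2$ on this set;
\item[(2)] $L_{x,\varepsilon}(\Sm^1)$ misses $\psi_{x'}(\Db)$, with no restriction on $x_2'$.
\end{itemize}
For both, suppose that $L_{x,\varepsilon}(z)=\psi_{x'}(z')$ along a sequence with $\varepsilon\to0$.

In case (1), let $z_*,z_*'\in\Sm^1$ be the parameters of $\gamma$. By (b), we can write $z=z_*e^{2i\tau}$ and $z'=z_*'e^{2i\tau'}$, where $\tau,\tau'\to0$ have nonnegative imaginary parts. Taylor expansion gives
\[
\tau'\xi'-\tau\xi=i\varepsilon(J-\Lambda\xi)+o(|\tau|+|\tau'|+\varepsilon).
\]
As $\xi,\xi'$ are independent over $\Cm$, we have $\tau,\tau'=O(\varepsilon)$. Taking the determinant with $\xi$ gives $\tau'=i\varepsilon\kappa+o(\varepsilon)$, which contradicts $\operatorname{Im}\tau'\ge0$.

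In case (2), $|z|=1$, and (b) forces $|z'|\to1$. Write $z'=z_*'e^{-2\tau}$ with $|z_*'|=1$ and $\tau\ge0$. Now evaluate $\xi,J$ at $z$ and $\xi'$ at $z_*'$. The equation reads
\[
c_x(z)+i\varepsilon(J-\Lambda\xi)=c_{x'}(z_*')+i\tau\xi'+O(\tau^2).
\]
The map $(\gamma,v)\mapsto\gamma+iv$ from $TN$ to $\Cm^2$ is a diffeomorphism near the zero section. Hence $\varepsilon(J-\Lambda\xi)=\tau\xi'+O(\tau^2)$. Take the real inner product with $\xi$. The left side is negative if $\Lambda$ is large. The right side is nonnegative, since $\xi'$ is close to $\xi$ when $U$ is small. This proves the claim.

{\em Step 3: moments.} Fix $x$ in the interior of $C$. Join it by a vertical segment to a point $x^*\in U'$ with $x_2^*>\max_Cx_2$. Fix a small $\varepsilon$, and let $\beta_\delta$ be a mollification of $\beta$ at scale $\delta$. In the Banach space of holomorphic maps $L\in C^1(\Db,\Cm^2)$, consider the open set $\mathcal U$ where $L(\Sm^1)$ misses $\operatorname{supp}\beta_\delta$ and $L(\Db)$ misses $\operatorname{supp}\dbar\beta_\delta$. For $k\ge0$, set
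\[
\mathcal I(L):=\int_\Dm L^*(\beta_\delta\wedge p^k\,dp),
\]
where $p$ is the first coordinate of $\Cm^2$.

The function $\mathcal I$ is continuous, and it is holomorphic on $\mathcal U$. Indeed, along a complex line $L+\lambda L_1$, the pulled-back form is $\dbar$-closed in $(\lambda,z)$ and vanishes near $|z|=1$. So the $\bar\lambda$-derivative of the integrand is the $\bar z$-derivative of a compactly supported function.

For small $\delta$, Step 2 shows that the displaced discs along the vertical segment form a path in $\mathcal U$, and that $L_{x^*,\varepsilon}$ misses $\operatorname{supp}\beta_\delta$ altogether. So $\mathcal I$ vanishes near $L_{x^*,\varepsilon}$. By the identity theorem, $\mathcal I(L_{x,\varepsilon})=0$.

Let $\varepsilon\to0$ and $\delta=\delta(\varepsilon)\to0$. The forms $\beta_\delta$ are uniformly bounded, and they converge locally uniformly near $\psi_x(\Dm)$. Therefore
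\[
0=\int_\Dm\psi_x^*(d\tilde h\wedge p^k\,dp)=\oint_{c_x}h\,p^k\,dp,\qquad k\ge0 .
\]
Since $p\circ\psi_x$ embeds $\Db$ in $\Cm$, these moment conditions say that $h\circ c_x\in\OO$. So $E_h$ contains the interior of $C$. As $E_h$ is closed, it contains $C$. \qed

\end{document}
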